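\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title[Scalar curvature and $L^p$ norms of one-forms]{Scalar curvature and $L^p$ norms of one-forms on three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
For a class $\alpha\in H_2(N,\partial N;\mathbb{Z})$ on an arbitrary compact, oriented $3$-manifold, we minimize the product of the $L^p$ norm of the dual cohomology class and the conjugate $L^q$ norm of the negative part of the scalar curvature, over all metrics with mean convex boundary. For every $p\in[1,\infty]$, the infimum is $4\pi\kappa_p$ times the Thurston norm of $\alpha$, where $\kappa_p$ is given by a one-dimensional variational problem. We find that $\kappa_p=1$ for $p\leq 5$, that $0<\kappa_p<1$ for $5<p<7$, and that $\kappa_p=0$ for $p\geq 7$. The case $p=2$ contains the characterizations of the Thurston norm due to Kronheimer--Mrowka, Stern, and Bray--Stern. For $5<p<7$, the proof rests on a new level set inequality for a semilinear equation.
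\end{abstract}

\section{Introduction}

A lower bound on the scalar curvature of a $3$-manifold limits the complexity of the surfaces needed to represent its homology. This principle goes back to the work of Schoen and Yau \cite{SY} on stable minimal surfaces. Kronheimer and Mrowka \cite{KM} gave it a sharp integral form. Using the Seiberg--Witten equations, they bounded the Thurston norm on a closed, irreducible $3$-manifold by the harmonic norm and the negative part of the scalar curvature,
\begin{equation}\label{km}
4\pi\|\alpha\|_{Th}\leq \|\alpha\|_2\|R^-\|_{L^2},
\end{equation}
and showed that the left side is the infimum of the right side over all metrics. The equality case was treated in \cite{IY}.

Stern \cite{St} found a proof of \eqref{km} through the level sets of harmonic maps to $S^1=\mathbb{R}/\mathbb{Z}$, which applies whenever there are no nonseparating spheres. Bray and Stern then established \eqref{km} on all closed, oriented $3$-manifolds \cite[Theorem 1.6]{BS}. They also proved it for manifolds with mean convex boundary in which every surface of genus zero is null-homologous relative to the boundary \cite[Corollary 1.4]{BS}.

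In this paper we solve the corresponding extremal problem for every pair of conjugate exponents, with no topological hypotheses. The answer changes character twice, at $p=5$ and at $p=7$.

Let $(N^3,g)$ be compact, connected and oriented, with possibly empty boundary. We write $R$ for the scalar curvature, $R^-=\max\{0,-R\}$, and $H_{\partial N}$ for the mean curvature of the boundary with respect to the outward normal $\nu$. For an oriented, properly embedded surface $\Sigma$, let $\chi_-(\Sigma)$ be the sum of $\max\{0,-\chi(S)\}$ over its components $S$. The \emph{Thurston norm} $\|\alpha\|_{Th}$ of $\alpha\in H_2(N,\partial N;\mathbb{Z})$ is the least value of $\chi_-$ on a representative of $\alpha$; it is a seminorm \cite{Th}. For $1\leq p\leq\infty$, set
$$\|\alpha\|_p=\|\alpha\|_{p,g}:=\inf\{\|dv\|_{L^p(N)}\mid v\in C^\infty(N,S^1)\text{ dual to }\alpha\}.$$
Throughout, $q$ is the exponent conjugate to $p$. Put $\kappa_1:=1$, and for $1<p\leq\infty$ define
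\begin{equation}\label{kappa}
\kappa_p:=\inf_w\left(\frac{\int (w+w'')_+^q\,w^{6-5q}\,ds}{\int w^{6-4q}\,ds}\right)^{1/q}.
\end{equation}
Here $w$ ranges over the smooth, positive, periodic functions on $\mathbb{R}$, of arbitrary period, and the integrals are taken over one period.

\begin{theorem}\label{main}
For every compact, connected, oriented $3$-manifold $N$, every $\alpha\in H_2(N,\partial N;\mathbb{Z})$, and every $p\in[1,\infty]$, we have
\begin{equation}\label{char}
\inf\{\|\alpha\|_{p,g}\|R_g^-\|_{L^q}\mid g\in Met(N),\ H_{\partial N}\geq 0\}=4\pi\kappa_p\|\alpha\|_{Th}.
\end{equation}
Moreover, $\kappa_p=1$ for $1\leq p\leq 5$, $\kappa_p=0$ for $7\leq p\leq\infty$, and
\begin{equation}\label{explicit}
\left(\frac{(7-p)(p+1)}{3(p-3)^2}\right)^{1/p}\leq\kappa_p<1\qquad\text{for }5<p<7.
\end{equation}
\end{theorem}

Thus the inequality $4\pi\|\alpha\|_{Th}\leq\|\alpha\|_p\|R^-\|_{L^q}$ holds in general exactly when $q\geq 5/4$, and it holds with some positive constant exactly when $q>7/6$. In the intermediate range we identify the best constant as \eqref{kappa}, though we know no closed formula for it.

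\begin{remark}
Apart from $p=2$, the closest earlier results known to us concern $p=1$ and $p=3$. The inequality for $p=1$ is a consequence of the Schoen--Yau stability argument; see also \cite{Nu,Am}. On closed, homologically atoroidal manifolds, Reznikov \cite{Re} compared the area and Thurston norms in this way. When also $\pi_2=0$, he passed to a Yamabe metric to bound $\|\alpha\|_3$ from below. Our treatment of $p\leq 5$ combines the same two ingredients.
\end{remark}

For $p\leq 5$ we obtain a finer estimate, which needs no sign condition on the boundary, together with a rigidity statement.

\begin{theorem}\label{bdry}
Let $1<p\leq 5$ and $\|\alpha\|_{Th}>0$. For any metric $g$ on $N$, there is a smooth function $\phi>0$ with $\|\phi^2\|_{L^p}=1$ such that
$$4\pi\|\alpha\|_{Th}\leq-\|\alpha\|_p\left(\int_N\big(2(5-p)(p-1)|d\phi|^2+R\phi^2\big)+2\int_{\partial N}H_{\partial N}\phi^2\right).$$
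If $H_{\partial N}\geq 0$, then $4\pi\|\alpha\|_{Th}\leq\|\alpha\|_p\|R^-\|_{L^q}$. Equality here forces $N$ to be covered isometrically by $\Sigma\times\mathbb{R}$, where $\Sigma$ is a compact surface of constant negative curvature with (possibly empty) geodesic boundary.
\end{theorem}

\begin{remark}
For $p=2$, this removes the topological hypothesis from the inequality of \cite[Corollary 1.4]{BS}. For boundaries that are not mean convex, our boundary term has a different form from that of \cite[Theorem 1.3]{BS}, and we do not claim to recover that estimate.
\end{remark}

The main difficulty lies in the range $5<p<7$. Here both the conformal argument and the Bochner formula for $p$-harmonic maps produce terms of the wrong sign. We use instead a map $u$ solving an equation of the form
$$\Delta u=F(|du|,u-v),$$
where $v$ is an arbitrary competitor in the definition of $\|\alpha\|_p$. This leads to the following counterpart of the inequality \cite[Theorem 1.1]{BS} for harmonic maps.

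\begin{theorem}\label{level}
Let $5<p<7$ and $0<\kappa<\kappa_p$. For any metric $g$ on $N$, every smooth $v:N\to S^1$ is homotopic to a $C^3$ map $u$, with $\partial_\nu u=0$ on $\partial N$ and $|\Delta u|\leq C|du|$ for some constant $C$, whose level sets $\Sigma_\theta=u^{-1}\{\theta\}$ satisfy
\begin{equation}\label{level.eq}
2\int_{\partial N}H_{\partial N}|du|-4\pi\int_{S^1}\chi(\Sigma_\theta)\leq\int_N\left(\frac{(R^-)^q}{q}+\frac{|dv|^p}{p\kappa^p}\right).
\end{equation}
\end{theorem}

The integration over level sets follows \cite{St,BS}, and equations with $|\Delta u|\leq C|du|$ were brought into this method by Hirsch, Kazaras and Khuri \cite{HKK}. The new points are the coupling to $v$ and the choice of $F$. In Section \ref{level.sec} we build $F$ from a subsolution of a first-order ordinary differential equation. In Section \ref{ode.sec} we show that such subsolutions exist for all $\kappa<\kappa_p$, because at the first value of $\kappa$ where they break down, the characteristics of the equation yield competitors in \eqref{kappa}. Section \ref{small.sec} proves Theorem \ref{bdry}. In Section \ref{large.sec} we pass from \eqref{level.eq} to the Thurston norm by cutting along minimal spheres, as in \cite{BS}. Section \ref{sharp.sec} constructs the minimizing metrics and completes the proof of Theorem \ref{main}.

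\section{Derivation of the level set inequality}\label{level.sec}

In this section we fix $5<p<7$ and set
$$n:=\frac{p-1}{2}\in(2,3),\qquad \beta:=\frac{(n-1)^2}{8}<\frac12.$$
For $\kappa>0$, consider the function
\begin{equation}\label{ham}
\cH_\kappa(\xi,\Gamma,P):=\beta(\Gamma+\xi P)^2-\frac12\Gamma^2-P+\frac1p+\frac{\kappa^q}{q}|P|^q,
\end{equation}
which is strictly convex in $P$. We call $\kappa$ \emph{admissible} if there is a smooth, odd, nondecreasing function $\Gamma:\mathbb{R}\to\mathbb{R}$, constant for large $\xi$, such that
\begin{equation}\label{sub}
\cH_\kappa(\xi,\Gamma(\xi),\Gamma'(\xi))\leq 0\quad\text{for all }\xi\in\mathbb{R}.
\end{equation}
Theorem \ref{level} follows from the next proposition and Lemma \ref{adm} below.

\begin{proposition}\label{level.prop}
The conclusion of Theorem \ref{level} holds for every admissible $\kappa$.
\end{proposition}

Fix such a $\kappa$ and $\Gamma$. Let $v_0$ be a harmonic map homotopic to $v$ with $\partial_\nu v_0=0$, and write $v_0=v+z_0$ with $z_0:N\to\mathbb{R}$. Choose $L>\max|dv_0|$ so large that
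\begin{equation}\label{L}
L^{-2n}\max R^-+L^{-1}\max\Gamma'\cdot\max|dv|\leq 1/p.
\end{equation}
Let $\psi$ be a smooth, bounded function on $(0,\infty)$ with $\psi(\sigma)=\sigma^n$ for $\sigma\leq L$ and $\mu:=\sigma\psi'/\psi\in[0,n]$. For $\sigma>0$ and $z\in\mathbb{R}$, define
$$\xi:=\frac{z\psi}{\sigma},\qquad G(\sigma,z):=\sigma\psi\,\Gamma(\xi),\qquad F:=\frac14\sigma G_\sigma+\frac12G,$$
and let $G=F=0$ at $\sigma=0$. Writing $P=\Gamma'(\xi)$, we have
$$G_\sigma=\psi\big((\mu+1)\Gamma+(\mu-1)\xi P\big),\qquad G_z=\psi^2P,$$
and therefore
\begin{equation}\label{G.id}
\frac\sigma8G_\sigma^2-\frac12GG_\sigma-\sigma G_z=\sigma\psi^2\left(\frac{(\mu-1)^2}{8}(\Gamma+\xi P)^2-\frac12\Gamma^2-P\right).
\end{equation}
Since $\Gamma$ and $\xi\Gamma'$ are bounded, $|F|\leq C\min\{\sigma,\sigma^2\}$. For $\sigma\leq L$ we have $zF\geq 0$. Since $n>2$, the function $F(|X|,z)$ is $C^2$ in the covector $X$ and in $z$.

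\begin{lemma}\label{exist}
There is $z\in C^3(N)$ such that $u=v+z$ satisfies
\begin{equation}\label{pde}
\Delta u=F(|du|,z)\text{ on }N,\qquad\partial_\nu u=0\text{ on }\partial N.
\end{equation}
\end{lemma}

\begin{proof}
For $\epsilon\in(0,1]$ and $t\in[0,1]$, consider the problem
$$\Delta y-\epsilon y=tF(|dv_0+dy|,z_0+y),\qquad\partial_\nu y=0.$$
At a maximum point of a solution, whether interior or on the boundary, we have $dy=0$ and $\Delta y\leq 0$. If $y>\max|z_0|$ there, then $F\geq 0$, since $|dv_0|\leq L$, and this contradicts the equation. Arguing in the same way at a minimum gives $|y|\leq\max|z_0|$.

As $|F|\leq C(1+|dy|)$, elliptic estimates and interpolation now bound $y$ in $W^{2,s}$ for each $s<\infty$, uniformly in $t$ and $\epsilon$. The Leray--Schauder theorem in $C^1(N)$ provides a solution for $t=1$, and we pass to a subsequential limit $y$ as $\epsilon\to0$. By Schauder theory $y\in C^3$, and we take $z=z_0+y$.
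\end{proof}

\begin{proof}[Proof of Proposition \ref{level.prop}]
Let $u$ be given by Lemma \ref{exist}, and let $\sigma=|du|$. On $\{\sigma>0\}$, put $\eta=\nabla u/\sigma$ and $\sigma_\eta=\langle\nabla\sigma,\eta\rangle$. Denote by $II$, $H=\Div\eta$ and $K$ the second fundamental form, mean curvature and Gauss curvature of the level sets, so that $\Delta u=\sigma_\eta+\sigma H$. For the vector field $Y:=\nabla\sigma-(\Delta u)\eta$, the Bochner formula and the Gauss equation give
\begin{align}
2\Div Y&=\sigma(R-2K+|II|^2-H^2)-2H\sigma_\eta+2\sigma^{-1}|\nabla^\Sigma\sigma|^2\notag\\
&\geq\sigma(R-2K)-\left(\tfrac12\sigma H^2+2H\sigma_\eta\right).\label{bochner}
\end{align}
(For a $p$-harmonic map, the last bracket would equal $\frac12(p-1)(p-5)\sigma_\eta^2/\sigma$, which has the wrong sign for $p>5$.) We compare this bracket with
$$\Div(G\eta)=GH+G_\sigma\sigma_\eta+G_z(\sigma-dv(\eta)).$$
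Substituting $\sigma_\eta=F-\sigma H$ and completing the square, we find that the difference $I:=\frac12\sigma H^2+2H\sigma_\eta-\Div(G\eta)$ is
$$I=-\frac32\sigma\Big(H-\frac12G_\sigma\Big)^2+\frac\sigma8G_\sigma^2-\frac12GG_\sigma-\sigma G_z+G_z\,dv(\eta).$$
Since $|\mu-1|\leq n-1$, it follows from \eqref{G.id} and \eqref{sub} that
$$I+\sigma R^-\leq-\sigma\psi^2\left(\frac1p+\frac{\kappa^q}{q}P^q\right)+\psi^2P|dv|+\sigma R^-.$$
Where $\sigma>L$, the right side is nonpositive by \eqref{L}. Where $\sigma\leq L$, we have $\psi^2=\sigma^{p-1}$, and two applications of Young's inequality bound the right side by
$$\mathcal{E}:=\frac{(R^-)^q}{q}+\frac{|dv|^p}{p\kappa^p}.$$
Together with \eqref{bochner}, this yields
\begin{equation}\label{ptwise}
-2\sigma K\leq\mathcal{E}+\Div(2Y+G\eta)\quad\text{on }\{\sigma>0\}.
\end{equation}

It remains to integrate across the critical set. The field $G\eta=\psi\Gamma\nabla u$ is $C^1$ on $N$, is tangent to $\partial N$, and vanishes to first order on $\{\sigma=0\}$. Hence $\int_{\{\sigma>0\}}\Div(G\eta)=0$.

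To handle $Y$, let $\varphi=(\sigma^2+\delta)^{1/2}$ and $Y_\delta=\nabla\varphi-\varphi^{-1}(\Delta u)\nabla u$. Then
$$\Div Y_\delta=\frac{|Hess(u)|^2-|\nabla\varphi|^2+Ric(\nabla u,\nabla u)-(\Delta u)^2}{\varphi}+\frac{\Delta u\,\langle\nabla u,\nabla\varphi\rangle}{\varphi^2}.$$
Since $|\nabla\varphi|\leq|Hess(u)|\leq C$ and $|\Delta u|\leq C\sigma^2$, we have $\Div Y_\delta\geq-C\sigma$ on all of $N$, uniformly in $\delta$. On $\partial N$, the Neumann condition gives $\langle Y_\delta,\nu\rangle=-\varphi^{-1}\langle\nabla u,D_{\nabla u}\nu\rangle$. As $\delta\to0$ this converges boundedly to $\sigma(k-H_{\partial N})$, where $k$ is the geodesic curvature of $\partial\Sigma_\theta$ in $\Sigma_\theta$, a bounded function. By Fatou's lemma, $\Div Y$ is integrable on $\{\sigma>0\}$ and
\begin{equation}\label{fatou}
\int_{\{\sigma>0\}}\Div Y\leq\int_{\partial N}\sigma(k-H_{\partial N}).
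\end{equation}

As $u\in C^3$, almost every $\theta$ is a regular value, and hence also a regular value of $u|_{\partial N}$. For such $\theta$, the Gauss--Bonnet formula and \eqref{ptwise} give
$$-4\pi\chi(\Sigma_\theta)\leq\int_{\Sigma_\theta}\sigma^{-1}\big(\mathcal{E}+\Div(2Y+G\eta)\big)-2\int_{\partial\Sigma_\theta}k.$$
By the coarea formulas on $N$ and $\partial N$, the right side is integrable in $\theta$. Integrating and using \eqref{fatou}, we obtain \eqref{level.eq}.
\end{proof}

\section{The one-dimensional problem}\label{ode.sec}

We first explain the geometric meaning of \eqref{kappa}. Let $g_\Sigma$ be a surface metric of scalar curvature $-1$, and write
$$w(s)^4(8\,ds^2+g_\Sigma)=dt^2+A(t)g_\Sigma,\qquad A=w^4,\quad dt=\sqrt8\,w^2ds.$$
The scalar curvature of this metric is given by
\begin{equation}\label{warp}
-R=w^{-5}(w+w'')=A^{-1}-2\dot h+\tfrac32h^2,\qquad h:=-\dot A/A.
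\end{equation}
Consequently,
\begin{equation}\label{kappa2}
\kappa_p^q=\inf_A\mathcal{Q}(A),\qquad\mathcal{Q}(A):=\frac{\int(R^-)^qA\,dt}{\int A^{1-q}\,dt},
\end{equation}
where $A$ is positive and periodic. By mollification, we may allow $A\in C^{1,1}$.

\begin{lemma}\label{values}
We have $\kappa_p=1$ for $p\leq5$, $\kappa_p<1$ for $p>5$, and $\kappa_p=0$ for $p\geq7$.
\end{lemma}

\begin{proof}
We may assume $p>1$. Put $r=6-4q$ and $W=1+w''/w$, and let $\langle\cdot\rangle$ denote the average with respect to $w^rds$. The quotient in \eqref{kappa} is $\langle W_+^q\rangle$, and integration by parts gives
$$\langle W\rangle=1+(1-r)\langle(w'/w)^2\rangle.$$
Constant functions show that $\kappa_p\leq1$. If $p\leq5$, then $r\leq1$, and Jensen's inequality gives $\kappa_p\geq1$. If $p>5$, then $r>1$. In this case, replacing a nonconstant $w$ by $w(\epsilon s)$ makes the quotient $1-q(r-1)\epsilon^2\langle(w'/w)^2\rangle+O(\epsilon^4)$, which is less than $1$ for small $\epsilon$.

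Now let $p\geq7$, so that $1\leq q\leq7/6$. For $\epsilon,\delta\in(0,1)$, take $w=\rho^{1+\epsilon}$ with $\rho=(\sin^2s+\delta^2)^{1/2}$. Since $|\rho'|\leq1$ and $\rho''+\rho=\delta^2(1+\delta^2)\rho^{-3}$, we have $W\leq4(\epsilon+\delta^2\rho^{-2})\rho^{-2}$. Noting that $6-6q+\epsilon r\geq-1+\epsilon$, we obtain by dominated convergence
$$\limsup_{\delta\to0}\int_0^\pi W_+^qw^r\leq(4\epsilon)^q\int_0^\pi(\sin s)^{6-6q+\epsilon r}ds.$$
The right side is $O(\epsilon^{q-1})$ if $q>1$ and $O(\epsilon)$ if $q=1$, while $\int_0^\pi w^r$ stays bounded below. Hence $\kappa_p=0$.
\end{proof}

\begin{remark}
In the last examples, the necks degenerate to the model $A\sim t^{4/3}$. This is the behavior of the zero area singularities studied by Bray and Jauregui \cite{BJ}.
\end{remark}

\begin{lemma}\label{adm}
Let $5<p<7$ and $\kappa>0$. Then $\kappa$ is admissible if
$$\text{\rm(a)}\quad\kappa^p<\frac{(7-p)(p+1)}{3(p-3)^2},\qquad\text{or}\qquad\text{\rm(b)}\quad\kappa<\kappa_p.$$
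\end{lemma}

\begin{proof}
Define $\Gamma_*>0$ by $(\frac12-\beta)\Gamma_*^2=1/p$, so that
\begin{equation}\label{H0}
\cH_\kappa(\xi,\Gamma,0)=(\tfrac12-\beta)(\Gamma_*^2-\Gamma^2),\qquad\partial_P\cH_\kappa(\xi,\Gamma,0)=2\beta\xi\Gamma-1.
\end{equation}
It suffices to find a nondecreasing $\Gamma\in C^1[0,\xi_1]$ with $\Gamma(0)=0$, $\Gamma(\xi_1)>\Gamma_*$ and $\cH_\kappa(\xi,\Gamma,\Gamma')<0$. Indeed, if we extend such a function by a constant and then by odd reflection, we have $\cH_\kappa\leq-c<0$ almost everywhere. By convexity in $P$, a fine enough even mollification then satisfies \eqref{sub}.

For (a), take $\Gamma=\kappa^{-p}\xi$. Then $\cH_\kappa=(4\beta-\frac12)\Gamma^2+(1-\kappa^{-p})/p$. This is negative on $\{0\leq\Gamma\leq\Gamma_*\}$ when $\kappa^{-p}>3\beta/(\frac12-\beta)$, which is condition (a).

For (b) we use a shooting argument. For $0<\kappa<1$, the open set
$$U_\kappa:=\{(\xi,\Gamma)\mid\cH_\kappa(\xi,\Gamma,P)<0\text{ for some }P>0\}$$
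contains the origin. On $U_\kappa$, let $P_\kappa(\xi,\Gamma)>0$ be the largest root of $\cH_\kappa$. We have $\partial_P\cH_\kappa>0$ at this root, so it depends smoothly on $(\kappa,\xi,\Gamma)$. Call $\kappa$ \emph{good} if the maximal solution in $U_\kappa$ of
\begin{equation}\label{ode}
\Gamma'=P_\kappa(\xi,\Gamma),\qquad\Gamma(0)=0,
\end{equation}
takes a value greater than $\Gamma_*$.

The good values form an open set. This set is nonempty: if $b$ is large and $\kappa$ is then small, we have $\cH_\kappa(\xi,\Gamma,b)<0$ on $[0,2\Gamma_*/b]\times[0,2\Gamma_*]$, so $P_\kappa>b$ on this rectangle and the solution leaves it through the top. Every positive number smaller than a good value is admissible, by the first paragraph.

From now on, let $\kappa$ be the supremum of the good values. We must show that $\kappa\geq\kappa_p$. We may assume $\kappa<1$, so that $\kappa$ itself is not good.

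Take good values increasing to $\kappa$, with solutions $\Gamma_j$ reaching $\Gamma_*$ at $\xi_j$. Since $(\xi_j,\Gamma_*)$ lies in the corresponding set $U$, \eqref{H0} and convexity give $2\beta\xi_j\Gamma_*<1$. The slopes $\Gamma_j'$ are uniformly bounded on $[0,\xi_j]$, by \eqref{ham}. A subsequence therefore converges to a nondecreasing Lipschitz function $\Gamma$ on an interval $[0,\xi_*]$, with
$$\Gamma(\xi_*)=\Gamma_*,\qquad2\beta\xi_*\Gamma_*\leq1,\qquad\cH_\kappa(\xi,\Gamma,\Gamma')\leq0\ \text{ a.e.}$$
The last inequality follows from convexity in $P$. By continuous dependence, $\Gamma$ solves \eqref{ode} for as long as its graph stays in $U_\kappa$. As $\kappa$ is not good, there is a first $\xi_0\in(0,\xi_*]$ with $(\xi_0,\Gamma(\xi_0))\notin U_\kappa$. On $[0,\xi_0)$ we write $P=\Gamma'>0$ and $\cH_P=\partial_P\cH_\kappa(\xi,\Gamma,P)>0$.

\begin{claim}\label{touch}
As $\xi\uparrow\xi_0$, we have $\cH_P\leq C(\xi_0-\xi)$, and $P$ tends to a limit, possibly zero.
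\end{claim}

To see this, suppose first that $2\beta\xi_0\Gamma(\xi_0)=1$. Using $\cH_\kappa(\xi,\Gamma,P)=0\leq\cH_\kappa(\xi,\Gamma,0)$, we get
$$\beta\xi^2P+\frac{\kappa^q}{q}P^{q-1}\leq1-2\beta\xi\Gamma\leq C(\xi_0-\xi).$$
Thus $P\to0$, and $\cH_P\leq2\beta\xi^2P+\kappa^qP^{q-1}\leq C(\xi_0-\xi)$.

Otherwise $2\beta\xi_0\Gamma(\xi_0)<1$. Near $(\xi_0,\Gamma(\xi_0))$, the minimum of $\cH_\kappa$ in $P$ is then attained at a smooth positive function $m(\xi,\Gamma)$. Along the graph of $\Gamma$, put $d(\xi):=-\cH_\kappa(\xi,\Gamma,m)$. Then $d\geq0$, and $d(\xi_0)=0$ by the choice of $\xi_0$. It follows that $\cH_\kappa(\xi_0,\Gamma(\xi_0),0)>0$, so $\Gamma(\xi_0)<\Gamma_*$ and $\xi_0<\xi_*$. Thus $d$ is defined and nonnegative on \emph{both} sides of $\xi_0$.

Since $\cH_\kappa(\xi,\Gamma,\Gamma')\leq0$ and $\cH_\kappa$ is uniformly convex in $P$ near $\xi_0$, we have $|\Gamma'-m|\leq C\sqrt d$ almost everywhere. Hence $d'=e+O(\sqrt d)$, where
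$$e(\xi):=-(\partial_\xi\cH_\kappa+m\,\partial_\Gamma\cH_\kappa)(\xi,\Gamma,m)$$
is Lipschitz. As $d$ has an interior minimum at $\xi_0$, we must have $e(\xi_0)=0$. The maximum $D$ of $d$ on $[\xi_0-\delta,\xi_0+\delta]$ therefore satisfies $D\leq C\delta(\delta+\sqrt D)$, so that $D\leq C\delta^2$. This gives $\cH_P\leq C|P-m|\leq C(\xi_0-\xi)$ and $P\to m(\xi_0,\Gamma(\xi_0))>0$, proving the claim.

\smallskip
We now use $\Gamma$ to construct competitors in \eqref{kappa2}. On the region where $\sigma>0$ and $\xi=z\sigma^{n-1}\in[0,\xi_0)$, set
$$G=\sigma^{n+1}\Gamma(\xi),\qquad h=\tfrac12G_\sigma,\qquad x=G_z=\sigma^{2n}P.$$
By \eqref{G.id} with $\psi=\sigma^n$, the equation $\cH_\kappa=0$ becomes
\begin{equation}\label{hj}
\frac12\sigma h^2-hG-\sigma x+\frac{\sigma^p}{p}+\frac{\kappa^qx^q}{q}=0.
\end{equation}
Consider the characteristic curve
$$\dot\sigma=\tfrac12(\sigma h-G),\qquad\dot z=\kappa^qx^{q-1}-\sigma,\qquad(\sigma,z)(0)=(1,0).$$
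Differentiating \eqref{hj} in $z$ and in $\sigma$ shows that, along this curve,
\begin{equation}\label{chars}
\dot x=hx,\qquad2\dot h=\tfrac32h^2+x-\sigma^{p-1}.
\end{equation}
Put $A:=1/x$. Then $h=-\dot A/A$, and \eqref{warp} gives $R=-\sigma^{p-1}$.

The function $B:=2\sigma h+zx-G=n\sigma^{n+1}(\Gamma+\xi P)$ is nonnegative and vanishes at $t=0$. It satisfies $\dot B=2\sigma\dot h+z\dot x$, so by \eqref{hj} and \eqref{chars},
$$q\frac{d}{dt}(AB)=(\kappa^qx^q-\sigma^p)A.$$
For any time $t_1>0$ in the domain of the curve, we conclude that
\begin{equation}\label{comp}
\int_0^{t_1}(R^-)^qA\,dt\leq\kappa^q\int_0^{t_1}A^{1-q}dt.
\end{equation}

Next, let $\Theta:=A\sigma^{n+1}=\sigma^{1-n}/P$. A direct computation gives $\dot\xi=\sigma^n\cH_P>0$ and
$$\frac{d\log\sigma}{d\xi}=\frac{(n-1)(\Gamma+\xi P)}{4\cH_P},\qquad\frac{d\log\Theta}{d\xi}=\frac{2\beta(\Gamma+\xi P)-\Gamma}{\cH_P}.$$
In particular, the curve passes through every $\xi\in[0,\xi_0)$. By Claim \ref{touch}, $\int^{\xi_0}d\xi/\cH_P=\infty$. If $P$ has a positive limit, the first formula gives $\sigma\to\infty$, and so $\Theta\to0$. If $P\to0$, the numerator in the second formula tends to $(2\beta-1)\Gamma(\xi_0)<0$, and again $\Theta\to0$.

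Finally, we close up the curve. At time $t_1$ we have $0\leq h\leq C\sigma^n$ and $A^{-1}\leq C\sigma^{2n}$. Continue $A$ over a further interval of length $\sigma(t_1)^{-n}$ by letting $h$ decrease linearly to zero. On this interval $A$ changes by a bounded factor and $|R|\leq C\sigma(t_1)^{2n}$. Since $2nq=2n+1$, the interval contributes at most $C\Theta(t_1)$ to $\int(R^-)^qA\,dt$.

Now $\dot A$ vanishes at both endpoints, so reflection extends $A$ to a periodic $C^{1,1}$ function. By \eqref{comp},
$$\kappa_p^q\leq\mathcal{Q}(A)\leq\kappa^q+C\Theta(t_1)\Big(\int_0^{t_1}A^{1-q}dt\Big)^{-1}.$$
Letting $\xi(t_1)\uparrow\xi_0$, we obtain $\kappa_p\leq\kappa$, as required.
\end{proof}

\section{Scalar curvature, mean curvature, and the Thurston norm for $p\leq5$}\label{small.sec}

We begin with the case $p=1$, which is a standard application of the stability inequality (cf. \cite{SY,Re,Am}). The inequality applies to each component of a minimizer separately, so spheres and disks cause no difficulty.

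\begin{lemma}\label{area}
If $R\geq-\lambda$ for a constant $\lambda\geq0$ and $H_{\partial N}\geq0$, then $4\pi\|\alpha\|_{Th}\leq\lambda\|\alpha\|_1$.
\end{lemma}

\begin{proof}
After a $C^2$-small conformal change and a small increase of $\lambda$, we may assume $H_{\partial N}>0$. Minimize mass among the relative integral cycles in $\alpha$. By interior and free boundary regularity \cite{Fe,Gr}, the minimizer is a sum $\sum m_iS_i$, with positive integer multiplicities, of disjoint, oriented, properly embedded, stable minimal surfaces meeting $\partial N$ orthogonally. Its mass is at most $\|\alpha\|_1$, by the coarea formula.

The stability inequality with test function $1$, the Gauss equation and the Gauss--Bonnet formula give
$$4\pi\chi(S_i)\geq\int_{S_i}(R+|II|^2)+2\int_{\partial S_i}H_{\partial N}\geq-\lambda\,Area(S_i).$$
Thus $4\pi\chi_-(S_i)\leq\lambda\,Area(S_i)$ for each $i$. We represent $\alpha$ by $m_i$ parallel copies of each $S_i$ and sum.
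\end{proof}

\begin{lemma}\label{conf}
Any metric $g$ on $N$ is conformal to a metric with minimal boundary whose scalar curvature is either nonnegative or identically $-1$. If $a^4g$ is of the second kind and $1<p<\infty$, then
\begin{equation}\label{holder}
\|\alpha\|_{1,a^4g}\leq\|a^4\|_{L^q}\|\alpha\|_{p,g}
\end{equation}
and
\begin{equation}\label{a.id}
\int_Na^{4q}=-\int_N\big(8(4q-5)a^{4q-6}|da|^2+Ra^{4q-4}\big)-2\int_{\partial N}H_{\partial N}a^{4q-4}.
\end{equation}
If in addition $p\leq5$ and $H_{\partial N}\geq0$, then $\|a^4\|_{L^q}\leq\|R^-\|_{L^q}$, with equality only if $R$ is a negative constant and $H_{\partial N}=0$.
\end{lemma}

\begin{proof}
The first statement is classical (cf. \cite{Es}). A first eigenfunction of $-8\Delta+R$, with boundary condition $4\partial_\nu a+H_{\partial N}a=0$, gives a conformal metric with minimal boundary and either $R\geq0$ or $R<0$. In the second case, small and large multiples of this eigenfunction are sub- and supersolutions of
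\begin{equation}\label{yam}
-8\Delta a+Ra=-a^5,\qquad4\partial_\nu a+H_{\partial N}a=0.
\end{equation}
So \eqref{yam} has a positive solution, and $a^4g$ is of the second kind.

The $L^1$ norm of $dv$ in the metric $a^4g$ is $\int_Na^4|dv|$, so \eqref{holder} is H\"older's inequality. Multiplying \eqref{yam} by $a^{4q-5}$ and integrating gives \eqref{a.id}. If $q\geq5/4$ and $H_{\partial N}\geq0$, then \eqref{a.id} yields
$$\int_Na^{4q}\leq\int_NR^-a^{4q-4}\leq\|R^-\|_{L^q}\|a^4\|_{L^q}^{q-1}.$$
Equality throughout forces $H_{\partial N}=0$ and $R=-a^4$. Then \eqref{yam} shows that $a$ is harmonic with Neumann condition, hence constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bdry}]
Since $\|\alpha\|_{Th}>0$, Lemma \ref{area} excludes the first alternative in Lemma \ref{conf}. Applying Lemma \ref{area} to $a^4g$ and using \eqref{holder}, we get
$$4\pi\|\alpha\|_{Th}\leq\|a^4\|_{L^q}\|\alpha\|_p.$$
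Let $\phi$ be the positive multiple of $a^{2q-2}$ with $\|\phi^2\|_{L^p}=1$. Because $8(4q-5)/(2q-2)^2=2(5-p)(p-1)$, the first inequality of the theorem follows from \eqref{a.id}. The second follows from the last part of Lemma \ref{conf}.

Suppose that equality holds in the second inequality. Then $H_{\partial N}=0$ and $R\equiv-\lambda<0$, so equality holds throughout
$$4\pi\|\alpha\|_{Th}\leq\lambda\|\alpha\|_1\leq\lambda\|\alpha\|_pVol(N)^{1/q}.$$
The closed one-form $\omega$ of least $L^p$ norm in the class dual to $\alpha$ therefore has constant nonzero length, and $\int_N|\omega|=\|\alpha\|_1$. Its Euler--Lagrange equation then says that $\omega=du$ for a harmonic map $u:N\to S^1$ with Neumann condition.

This map is a fibration, so all components of its fibers are diffeomorphic. They have negative Euler characteristic, since $\|\alpha\|_{Th}>0$. The inequality for harmonic maps \cite[Theorem 1.1]{BS} now reads
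$$\int_N\frac{|Hess(u)|^2}{|du|}-\lambda\int_N|du|\leq4\pi\int_{S^1}\chi(\Sigma_\theta)\leq-4\pi\|\alpha\|_{Th}=-\lambda\int_N|du|.$$
Thus $\nabla u$ is parallel, and its flow gives the required covering.
\end{proof}

\section{Scalar curvature and the Thurston norm for $5<p<7$}\label{large.sec}

The goal of this section is the following estimate.

\begin{proposition}\label{large}
Let $5<p<7$ and let $\kappa$ be admissible. If $H_{\partial N}\geq0$, then
$$4\pi\kappa\|\alpha\|_{Th}\leq\|\alpha\|_p\|R^-\|_{L^q}.$$
\end{proposition}

We first treat a closed manifold $M$. As in \cite{BS}, we rely on the theorem of Meeks and Yau \cite[Theorems 5 and 7]{MY}. It provides a finite disjoint union $Z\subset M$ of embedded minimal spheres and projective planes, whose parametrizations by $S^2$ generate $\pi_2(M)$ as a $\pi_1(M)$-module. In contrast with \cite{BS}, we cut along all of $Z$, including its separating components. The result is a compact, possibly disconnected manifold $M'$ whose boundary consists of minimal spheres.

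Let $v:M\to S^1$ be dual to $\alpha$. Applying Proposition \ref{level.prop} to $v$ on each component of $M'$, we obtain a map $u:M'\to S^1$.

\begin{lemma}\label{genus}
For every regular value $\theta$ of $u$, we have $\|\alpha\|_{Th}\leq-\chi(\Sigma_\theta)$.
\end{lemma}

\begin{proof}
Each boundary curve of $\Sigma_\theta$ bounds a disk in $\partial M'$. Attaching these disks, innermost first, and pushing them into the interior, we obtain a closed embedded surface $\hat\Sigma$. Its components have the same genera and relative homology classes as those of $\Sigma_\theta$ (cf. \cite[Lemma 4.3]{BS}).

We claim that no component $S$ of $\Sigma_\theta$ has genus zero. Let $\tilde M$ be the universal cover of $M$, let $\tilde Z$ be the preimage of $Z$, and let $\tilde M'$ be $\tilde M$ cut along $\tilde Z$. The spheres in $\tilde Z$ generate $H_2(\tilde M)=\pi_2(M)$, so the map
$$H_2(\tilde M)\to H_2(\tilde M,\tilde Z)\cong H_2(\tilde M',\partial\tilde M')$$
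is zero. If $S$ has genus zero, it caps off to a sphere. It therefore lifts to a compact surface $\tilde S\subset\tilde M'$ that is null-homologous relative to the boundary. Hence $\tilde S$ cuts off a compact region $\Omega\subset\tilde M'$.

On $\tilde M'$, the map $u=v+z$ lifts to a real-valued function. This function is constant on $\tilde S$, satisfies the Neumann condition on $\partial\tilde M'$, and solves an equation $\Delta u=\langle b,\nabla u\rangle$ with $b$ bounded. By the strong maximum principle and the Hopf lemma, it is constant on $\Omega$. This contradicts the regularity of $\theta$ and proves the claim.

It follows that $\chi_-(\hat\Sigma)=-\chi(\hat\Sigma)\leq-\chi(\Sigma_\theta)$. Since $u$ is homotopic to $v$ on $M'$, the classes $[\hat\Sigma]$ and $\alpha$ agree in $H_2(M,Z)$. Their difference thus comes from $H_2(Z)$, which is generated by spheres. Adding parallel copies of these spheres to $\hat\Sigma$, we obtain an embedded representative of $\alpha$ with the same value of $\chi_-$.
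\end{proof}

To pass to manifolds with boundary, we use the double $DN=N_1\cup N_2$. Let $D\alpha\in H_2(DN;\mathbb{Z})$ be dual to the composition of the folding map $DN\to N$ with a map dual to $\alpha$.

\begin{lemma}\label{double}
We have $\|D\alpha\|_{Th}\geq2\|\alpha\|_{Th}$.
\end{lemma}

\begin{proof}
Consider closed, oriented, embedded surfaces $S\subset DN$ transverse to $\partial N$, such that $\chi_-(S)\leq\|D\alpha\|_{Th}$ and each half $S\cap N_i$ represents a class of norm $\|\alpha\|_{Th}$. A norm-minimizing representative of $D\alpha$ is such a surface. Choose one that meets $\partial N$ in the fewest curves.

Suppose that one half, say $S\cap N_1$, has a disk component $E$. Let $E'\subset N_2$ be a small perturbation of its mirror image, transverse to $S$, whose boundary is a parallel copy of $\partial E$. Compressing $S$ along innermost subdisks of $E'$, we may arrange that $S\cap E'=\varnothing$. These compressions do not increase $\chi_-(S)$, and they change neither $S\cap\partial N$ nor the classes of the halves.

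Now replace $E$ by the union of $E'$ with the annulus between $\partial E$ and $\partial E'$, pushed into $N_2$. This preserves $\chi_-(S)$. It changes the class of each half by that of a disk, which does not affect its seminorm. The new surface meets $\partial N$ in fewer curves, a contradiction.

So neither half contains a disk, and therefore
$$\chi_-(S)=\chi_-(S\cap N_1)+\chi_-(S\cap N_2)\geq2\|\alpha\|_{Th}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
On a closed manifold $M$, Lemma \ref{genus} and \eqref{level.eq} give
$$4\pi\|\alpha\|_{Th}\leq\frac1q\|R^-\|_{L^q}^q+\frac1p\big(\kappa^{-1}\|dv\|_{L^p}\big)^p$$
for every metric and every $v$ dual to $\alpha$. Replacing $g$ by $c^2g$ multiplies $\|R^-\|_{L^q}$ by $c^{1-3/p}$ and divides $\|dv\|_{L^p}$ by the same factor. Taking the infimum over $c>0$ and over $v$ proves the closed case.

Now suppose $\partial N\neq\varnothing$. Since $H_{\partial N}\geq0$, Miao's smoothing \cite[Proposition 3.1]{Mi} applies to the doubled metric. It gives metrics $g_\delta$ on $DN$ that converge uniformly to the doubled metric, agree with it outside a $\delta$-neighborhood of $\partial N$, and have scalar curvature bounded below independently of $\delta$. We may take them to be smooth. Then
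$$\limsup_{\delta\to0}\|R_{g_\delta}^-\|_{L^q}\leq2^{1/q}\|R_g^-\|_{L^q},\qquad\limsup_{\delta\to0}\|D\alpha\|_{p,g_\delta}\leq2^{1/p}\|\alpha\|_{p,g}.$$
The result follows from the closed case and Lemma \ref{double}.
\end{proof}

\section{Sharpness of the constants}\label{sharp.sec}

It remains to construct metrics approaching the infimum in \eqref{char}. We use the neck-stretching construction of \cite{KM,St}, with warped necks in place of products.

\begin{lemma}\label{upper}
For every $p\in[1,\infty]$, the infimum in \eqref{char} is at most $4\pi\kappa_p\|\alpha\|_{Th}$.
\end{lemma}

\begin{proof}
Suppose first that $p>1$. Fix $\epsilon>0$ and a smooth, positive function $A$ of period $\ell$. Let $\bigcup\Sigma_i$ be a norm-minimizing representative of $\alpha$. On the components with $\chi(\Sigma_i)<0$, choose metrics $g_i$ with scalar curvature $-1$ and geodesic boundary; their total area is $4\pi\|\alpha\|_{Th}$. On the other components, choose metrics $g_i$ with nonnegative curvature, geodesic boundary, and total area at most $\epsilon$.

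Take a metric on $N$ which, on a collar of $\Sigma_i$, equals $dt^2+A(t)g_i$ in the first case and $dt^2+g_i$ in the second. The boundary of $N$ is minimal within these collars. After a conformal change that is trivial near the $\Sigma_i$, it is minimal everywhere.

For a large integer $j$, set $T=j\int_0^\ell A^{1-q}dt$. Cut along each $\Sigma_i$, and insert $j$ periods of the warped product in the first case and a product of length $T$ in the second. Define a Lipschitz map $v$ dual to $\alpha$ that is constant off the necks, with $dv=A^{1-q}dt/T$ on the warped necks and $dv=dt/T$ on the others. Then
$$\|\alpha\|_p\leq\|dv\|_{L^p}\leq(4\pi\|\alpha\|_{Th}+\epsilon)^{1/p}\,T^{-1/q},$$
while
$$\|R^-\|_{L^q}^q=4\pi\|\alpha\|_{Th}\,\mathcal{Q}(A)\,T+O(1)\qquad\text{as }j\to\infty.$$
We let $j\to\infty$, then $\epsilon\to0$, and finally take the infimum over $A$, using \eqref{kappa2}.

For $p=1$, apply Lemma \ref{conf} to the metrics $g$ just constructed for $p=2$. In either alternative, the resulting metric $\tilde g$ has minimal boundary and satisfies
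$$\|\alpha\|_{1,\tilde g}\|R_{\tilde g}^-\|_{L^\infty}\leq\|\alpha\|_{2,g}\|R_g^-\|_{L^2}.$$
Since $\kappa_1=\kappa_2=1$, this proves the remaining case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{values} gives the values of $\kappa_p$ for $p\leq5$ and $p\geq7$, as well as the upper bound in \eqref{explicit}. Lemma \ref{upper} gives one inequality in \eqref{char}. The opposite inequality is trivial if $p\geq7$ or $\|\alpha\|_{Th}=0$. Otherwise, it follows from Lemma \ref{area} for $p=1$, from Theorem \ref{bdry} for $1<p\leq5$, and from Proposition \ref{large} and Lemma \ref{adm}(b) for $5<p<7$.

Finally, let $5<p<7$, and apply Proposition \ref{large} and Lemma \ref{upper} to any class of positive Thurston norm, such as the fiber class in the product of a genus two surface with a circle. This shows that every admissible $\kappa$ is at most $\kappa_p$. The lower bound in \eqref{explicit} now follows from Lemma \ref{adm}(a).
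\end{proof}

\begin{thebibliography}{99}
\bibitem{Am} L. Ambrozio. Rigidity of area-minimizing free boundary surfaces in mean convex three-manifolds. \emph{J. Geom. Anal.} 25:1001--1017, 2015.
\bibitem{BJ} H. Bray and J. Jauregui. A geometric theory of zero area singularities in general relativity. arXiv:0909.0522
\bibitem{BS} H. Bray and D. Stern. Scalar curvature and harmonic one-forms on three-manifolds with boundary. arXiv:1911.06803
\bibitem{Es} J. Escobar. The Yamabe problem on manifolds with boundary. \emph{J. Differential Geom.} 35:21--84, 1992.
\bibitem{Fe} H. Federer. \emph{Geometric Measure Theory.} Springer, 1969.
\bibitem{Gr} M. Gr\"uter. Optimal regularity for codimension one minimal surfaces with a free boundary. \emph{Manuscripta Math.} 58:295--343, 1987.
\bibitem{HKK} S. Hirsch, D. Kazaras, and M. Khuri. Spacetime harmonic functions and the mass of $3$-dimensional asymptotically flat initial data for the Einstein equations. \emph{J. Differential Geom.} 122:223--258, 2022.
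\bibitem{IY} M. Itoh and T. Yamase. The dual Thurston norm and the geometry of closed $3$-manifolds. \emph{Osaka J. Math.} 43:121--129, 2006.
\bibitem{KM} P. Kronheimer and T. Mrowka. Scalar curvature and the Thurston norm. \emph{Math. Res. Lett.} 4:931--937, 1997.
\bibitem{MY} W. Meeks and S.-T. Yau. Topology of three dimensional manifolds and the embedding problems in minimal surface theory. \emph{Ann. Math.} 112:441--484, 1980.
\bibitem{Mi} P. Miao. Positive mass theorem on manifolds admitting corners along a hypersurface. \emph{Adv. Theor. Math. Phys.} 6:1163--1182, 2002.
\bibitem{Nu} I. Nunes. Rigidity of area-minimizing hyperbolic surfaces in three-manifolds. \emph{J. Geom. Anal.} 23:1290--1302, 2013.
\bibitem{Re} A. Reznikov. Yamabe spectra. arXiv:dg-ga/9411002
\bibitem{SY} R. Schoen and S.-T. Yau. Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature. \emph{Ann. Math.} 110:127--142, 1979.
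\bibitem{St} D. Stern. Scalar curvature and harmonic maps to $S^1$. arXiv:1908.09754
\bibitem{Th} W. Thurston. A norm for the homology of $3$-manifolds. \emph{Mem. Amer. Math. Soc.} 59(339):99--130, 1986.
\end{thebibliography}
\end{document}
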